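\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
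\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Large Real and Complex Correlated Wishart Matrices:\\
Classification and Universality of the Local Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the local eigenvalue statistics of real and complex sample covariance matrices $X\Sigma X^*$ with no assumption on the eigenvalues of $\Sigma$ or on the aspect ratio, and no regularity condition at the point under study. The entries of $X$ are i.i.d.\ with a bounded density and finite moments, and $\Sigma$ is diagonal unless they are Gaussian. We list all the microscopic profiles that the Mar\v cenko--Pastur deterministic equivalent can have. Apart from two explicit degenerate situations, we prove that the local statistics converge to a limit determined by the profile and the symmetry class. A flat profile gives the sine process. The other profiles form two infinite-dimensional families, which contain the Airy, Pearcey and Bessel cases and a continuum of further universality classes. We also prove a local law of optimal order whose constants depend neither on $\Sigma$ nor on the dimensions.
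\end{abstract}

\tableofcontents

\section{Introduction}

The global spectrum of a large sample covariance matrix is described by the equation of Mar\v cenko and Pastur \cite{MP,SC}, whatever the population covariance $\Sigma$. The local theory has been built one kind of point at a time. For $\Sigma=I$, universality holds in the bulk, at the soft edges and at the hard edge \cite{TV1,TV2,PY}. For general $\Sigma$ and complex Gaussian entries, determinantal formulas give the Airy and Bessel kernels at the edges \cite{EK,HHN1}, and Hachem, Hardy and Najim \cite{HHN2} obtained the Pearcey kernel at cusp points. The soft edge results extend to real and non-Gaussian entries \cite{BPZ,LS,KY,FJ}; see \cite{CL} for recent work on dependent coordinates.

The edge and cusp theorems for general $\Sigma$ assume a regularity condition. In the form used in \cite{HHN1,HHN2}, the eigenvalues of $\Sigma^{-1}$ must stay away from the value of the limiting Cauchy transform at the point under study. Cusp universality for Wigner-type and correlated matrices \cite{EKS,EHR} rests on a boundedness hypothesis of the same nature. Some condition is needed to get the classical kernels, as the transition of Baik, Ben Arous and P\'ech\'e \cite{BBP} shows, and the survey \cite{HHN3} predicts more exotic behaviour for general $\Sigma$. The closest results on non-regular points concern the deformed GUE. For initial densities vanishing like $|x|^\gamma$, Claeys, Neuschel and Venker \cite{CNV1,CNV2} found sine, Airy and Pearcey statistics in certain ranges of $\gamma$; their Pearcey theorem needs $\gamma>3$.

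This leaves two questions. Which local limits occur when nothing is assumed on the eigenvalues of $\Sigma$? And are they independent of the law of the entries? We answer both, for real and complex matrices. We zoom in on the deterministic equivalent at the scale of individual eigenvalues and classify the possible limits, which we call profiles (Proposition \ref{prop:class}). We then show that the profile determines the local statistics (Theorem \ref{th:main}). The two exceptions are described in Remark \ref{rem:cond}.

No determinantal formula is used. For Gaussian entries, an exact integration by parts identity gives the response of a local observable to a change of one eigenvalue of $\Sigma$. It shows that the distant population eigenvalues matter only through four power sums. We then run a replacement argument on $\Sigma$ itself, keeping these sums fixed. The identity involves an operator of Dunkl type, a tool used at the soft edge in \cite{GXZ}. To change the law of the entries, we show that a bound on the trace of the resolvent already forces optimal bounds on its entries. No stability analysis at the singularity is needed.

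We borrow several ideas: the description of local statistics by random Nevanlinna functions \cite{AW}, the derivation of an optimal local law from loop equations \cite{BMP}, the method of characteristics \cite{HL}, and Lindeberg's method \cite{TV2}, including its self-consistent form \cite{KY}. To identify the limit in the bulk we use the recent theorem of Bourgade and Huang \cite{BH} that the loop equations characterize the sine process.

The results are stated in Section \ref{sec:results}. Section \ref{sec:det} contains the deterministic analysis and Section \ref{sec:res} the resolvent estimates. The local law is proved in Section \ref{sec:ll}, and the main theorem in Sections \ref{sec:sing} and \ref{sec:flat}.

\section{Statement of the main results}\label{sec:results}

\subsection{The matrix model and assumptions}

Let $X$ be an $N\times n$ matrix with columns $\bx_j$, let $\Sigma=\diag(\lambda_1,\dots,\lambda_n)$ with $\lambda_j>0$, and set
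\[
M=X\Sigma X^*=\sum_{j=1}^n\lambda_j\bx_j\bx_j^* .
\]
The eigenvalues of $M$ are $x_1,\dots,x_N$. The usual factor $1/N$ is absorbed in $\Sigma$. We call the numbers $a_j=1/\lambda_j$ the \textbf{poles}.

\begin{assumption}\label{ass}
The entries of $X$ are i.i.d.\ and centred, with $\E|X_{11}|^2=1$. They are either real ($\beta=1$), or complex with i.i.d.\ real and imaginary parts ($\beta=2$). The law of $\Re X_{11}$ has a bounded density and finite moments of all orders.
\end{assumption}

This is our only standing assumption. In asymptotic statements $N\to\infty$, possibly along a subsequence, the law of the entries is fixed, and $n$ and $\Sigma$ depend on $N$ arbitrarily. For Gaussian entries, taking $\Sigma$ diagonal is no restriction.

\subsection{The deterministic equivalent and the local law}

Let $\C_\pm$ be the open upper and lower half-planes, and set
\[
s(z)=\Tr(z-M)^{-1},\qquad g(w)=\frac Nw+\sum_{j=1}^n\frac1{a_j-w}.
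\]
For $z\in\C_+$ the equation $g(w)=z$ has a unique solution $w=\omega(z)$ in $\C_-$. The function $\omega$ is the Cauchy transform of a positive measure of mass $N$, the deterministic equivalent, and it extends continuously to $\R\setminus\{0\}$ \cite{MP,SC}.

\begin{theorem}\label{th:ll}
For every $p\ge1$ there is a constant $C_p$, depending only on $p$ and the law of the entries, such that for all $N$, $n$, $\Sigma$ and $z\in\C_+$,
\[
\|s(z)-\omega(z)\|_{L^p}\le\frac{C_p}{\Im z}.
\]
\end{theorem}

Bounds without logarithmic loss were obtained for $\Sigma=I$ in \cite{KM} and for $\beta$-ensembles in \cite{BMP}. Here the bound is uniform over all spectra of $\Sigma$.

\subsection{Windows and profiles}

\begin{definition}
A \textbf{window} is a triple $(E,\ell,c)\in\R\times(0,\infty)\times\R$ depending on $N$. Set
\[
S_N(\zeta)=\ell\big(s(E+\ell\zeta)-c\big),\qquad W_N(\zeta)=\ell\big(\omega(E+\ell\zeta)-c\big).
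\]
The window has \textbf{profile} $W:\C_+\to\C_-$ if $W_N\to W$ locally uniformly.
\end{definition}

Every sequence of energies $E>0$ has such a window along a subsequence. Indeed, choose $\ell$ with $\ell\,|\Im\omega(E+i\ell)|=1$ and let $c=\Re\omega(E+i\ell)$. Then $W_N(i)=-i$, and Montel's theorem applies.

\begin{proposition}\label{prop:class}
A profile is either constant, in which case we call it \textbf{flat}, or satisfies $h(W(\zeta))=\zeta$ for a function $h$ of exactly one of the following two types.
\begin{itemize}
\item \textbf{Soft:}
\[
h(w)=\mu w^3+P(w)+\sum_j\Big(\frac1{\alpha_j-w}-P_j(w)\Big),
\]
where $\mu\ge0$, $P$ is a real polynomial of degree at most two, $\alpha_j\in\R$ and $\sum(1+|\alpha_j|)^{-4}<\infty$. Here $P_j(w)=\alpha_j^{-1}+\alpha_j^{-2}w+\alpha_j^{-3}w^2$ if $|\alpha_j|>1$, and $P_j=0$ otherwise.
\item \textbf{Hard:}
\[
h(w-c_0)=\frac\nu w-\frac\sigma{w^2}+\tau w-e+\sum_{\alpha_j\le1}\frac{\alpha_j}{w(\alpha_j-w)}+\sum_{\alpha_j>1}\frac w{\alpha_j(\alpha_j-w)},
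\]
where $c_0,e\in\R$, $\nu\in\mathbb Z$, $\sigma,\tau\ge0$, $\alpha_j>0$ and $\sum\min(\alpha_j,\alpha_j^{-2})<\infty$.
\end{itemize}
The sums may be empty, finite or infinite. Conversely, every such $h$ that maps some point of $\C_-$ into $\C_+$ arises from a profile.
\end{proposition}

The classical soft edge, cusp and hard edge correspond to $h=\pm w^2$, $h=w^3-\tau w$ and $h=\nu/w-\sigma/w^2$.

\subsection{Universality}

Consider the following two conditions as $\eta\to\infty$:
\begin{align}
\eta\,|\Im W(i\eta)|&\to\infty,\label{C1}\\
W(i\eta)/\eta&\to0.\label{C2}
\end{align}

\begin{theorem}\label{th:main}
Let a window have a profile $W$ satisfying \eqref{C1}. If the entries are not Gaussian, assume also \eqref{C2}. Then $S_N$ converges in law, for locally uniform convergence on $\C_+$, and the law of the limit depends only on $\beta$ and $W$. In particular the point process
\begin{equation}\label{pp}
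\sum_k\delta_{(x_k-E)/\ell}
\end{equation}
converges in law, for the vague topology, to a limit depending only on $\beta$ and $W$. If $W$ is flat, this limit is the $\mathrm{Sine}_\beta$ process of intensity $|\Im W|/\pi$.
\end{theorem}

\begin{remark}\label{rem:cond}
Condition \eqref{C1} fails only when $W$ is a real constant plus the Cauchy transform of a finite measure. The window then sees finitely many eigenvalues and nothing of the others. We do not treat this case.

Condition \eqref{C2} cannot be dropped. It fails at an isolated outlier, where $h(w)=-tw-1/w$, and the fluctuations of an outlier depend on the fourth moment of the entries \cite{BY}.
\end{remark}

\begin{remark}
For a soft profile, the proof constructs the limit from explicit deformed GOE or GUE matrices, see \eqref{dbm}. We do not compute its correlation functions in general.
\end{remark}

\subsection{Sine, Airy, Pearcey and other limits}

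Theorem \ref{th:main} reduces questions on local statistics to calculus on $g$. We give three examples.

\begin{corollary}\label{cor:sine}
Let $E>0$ and $y=-\Im\omega(E)>0$. If $y^2|g'(\omega(E))|\to\infty$, then \eqref{pp} with $\ell=1/y$ converges to $\mathrm{Sine}_\beta$. In particular, suppose that the $\lambda_j$, $n/N$ and $E/N$ stay in a compact subset of $(0,\infty)$. Then sine statistics hold whenever the density $y/\pi$ of the deterministic equivalent of $M/N$ at $E/N$ is much larger than $N^{-1/4}$.
\end{corollary}

The exponent $1/4$ is optimal, because the density has order $N^{-1/4}$ in the Pearcey window.

\begin{corollary}\label{cor:poly}
Let $c\in\R$ and $\ell>0$ satisfy $\ell\min(|c|,|c-a_1|,\dots,|c-a_n|)\to\infty$, and let $E=g(c)$.
\begin{itemize}
\item[(a)] If $g'(c)=0$, $g''(c)=2\ell^3$ and $g'''(c)=o(\ell^4)$, then \eqref{pp} converges to the $\mathrm{Airy}_\beta$ process.
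\item[(b)] If $g''(c)=0$, $g'''(c)=6\ell^4$ and $g'(c)/\ell^2\to-\tau\in\R$, then \eqref{pp} has a limit depending only on $\beta$ and $\tau$. For $\beta=2$ it is the determinantal process with the Pearcey kernel $\mathrm K^{(\tau)}_{\mathrm{Pe}}$ of \cite{HHN2}.
\end{itemize}
\end{corollary}

The regularity condition of \cite{HHN1,HHN2} asks that $\min_j|c-a_j|$ be of order one. With the usual sizes of $\ell$, the corollary only needs it to be much larger than $N^{-1/3}$ at an edge and $N^{-1/4}$ at a cusp.

\begin{corollary}\label{cor:new}
For $1<\gamma<3$ let $\alpha_j=j^{1/(\gamma+1)}$ and
\[
h_\gamma(w)=\sum_{j\ge1}\frac{2w^3}{\alpha_j^2(\alpha_j^2-w^2)} .
\]
Each $h_\gamma$ arises from a soft profile satisfying \eqref{C1} and \eqref{C2}. For each $\beta$, the corresponding universal point processes are pairwise distinct, even up to affine changes of variable.
\end{corollary}

The points $\pm\alpha_j$ are the quantiles of a density vanishing like $|x|^\gamma$, in the range left open in the symmetric case of \cite{CNV2}.

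\section{The profiles: Proofs of Proposition \ref{prop:class} and of the corollaries}\label{sec:det}

The problem is invariant under multiplication of $\Sigma$ by a positive constant. Whenever a window is given, we therefore take $\ell=1$ and write
\[
\alpha_j=a_j-c,\qquad h_N(w)=g(c+w)-E=\frac N{w+c}-E+\sum_j\frac1{\alpha_j-w},
\]
so that $h_N(W_N(\zeta))=\zeta$. For a point $\omega\in\C_-$ we always write
\[
y=-\Im\omega,\qquad b_j=\frac1{a_j-\omega},\qquad\text{so that}\quad |b_j|\le \frac1y,\quad \Im b_j=-y|b_j|^2 .
\]

\subsection{A uniform Taylor expansion}

\begin{lemma}\label{lem:taylor}
Let the $a_j$ be real, of any sign. Let $\omega\in\C_-$, $z=g(\omega)$ and $\kappa=\omega^2g'(\omega)$, and assume $\eta=\Im z\ge0$. Then
\begin{gather}
\frac{Ny}{|\omega|^2}=\eta+y\sum_j|b_j|^2,\label{imag}\\
|\kappa|\ge\frac{|\omega|^2\eta}y+2y^2\sum_ja_j^2|b_j|^4,\label{key}\\
w^2(g(w)-z)=\kappa(w-\omega)+\kappa'(w-\omega)^2+(w-\omega)^3\sum_j\frac{a_j^2b_j^3}{a_j-w},\qquad|\kappa'|\le\frac{2|\kappa|}y.\label{taylor}
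\end{gather}
\end{lemma}

\begin{proof}
Identity \eqref{imag} is the imaginary part of $g(\omega)=z$. Since $-\kappa=N-\sum(\omega b_j)^2$, it gives
\[
-\Re\kappa=|\omega|^2\eta/y+2\sum_j\big(\Im(\omega b_j)\big)^2 .
\]
As $\omega b_j=a_jb_j-1$, we get \eqref{key}. The function $w^2(g(w)-z)$ is a quadratic polynomial plus $\sum a_j^2/(a_j-w)$, which gives the expansion in \eqref{taylor}. At $w=\bar\omega$ it yields
\[
4y^2|\kappa'|\le2\eta|\omega|^2+2y|\kappa|+8y^3\sum_j a_j^2|b_j|^4\le8y|\kappa|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:class}}\label{sec:class}

Let $W$ be non-constant. By Hurwitz's theorem it is injective, and $h_N\to W^{-1}$ locally uniformly on $W(\C_+)$. At $\omega=c+W_N(i)$ the derivative $g'(\omega)=1/W_N'(i)$ is bounded, so \eqref{key} gives
\begin{equation}\label{fourth}
\sum_j\frac{a_j^2}{(1+|\alpha_j|)^4}\le C(1+c^2).
\end{equation}
We pass to subsequences freely. Suppose first that $|c|\to\infty$. Then
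\begin{equation}\label{softrep}
\Big(1+\frac wc\Big)^2h_N(w)=\Pi_N(w)+\sum_j\frac{a_j^2}{c^2}\Big(\frac1{\alpha_j-w}-P_j(w)\Big),
\end{equation}
with $\Pi_N$ a real polynomial of degree at most two. For $|\alpha_j|>1$ the bracket equals $w^3/(\alpha_j^3(\alpha_j-w))$. By \eqref{fourth}, each compact set contains boundedly many $\alpha_j$, and we may assume that they converge. The sum then converges to a function of soft type, with
\[
\mu=\lim_{R\to\infty}\lim_{N\to\infty}\sum_{|\alpha_j|>R}(a_j/c)^2\alpha_j^{-4}.
\]
Since the left side of \eqref{softrep} converges on an open set, so does $\Pi_N$.

Suppose next that $c\to c_0\in\R$. Now \eqref{fourth} bounds $\sum\min(a_j^2,a_j^{-2})$, and
\[
g(w)-E=\frac{\nu_N}w-\frac{\sigma_N}{w^2}-e_N+\sum_{a_j\le1}\frac{a_j^2}{w^2(a_j-w)}+\sum_{a_j>1}\frac w{a_j(a_j-w)},
\]
with $\nu_N\in\mathbb Z$ and $\sigma_N=\sum_{a_j\le1}a_j$. Both sums are locally bounded on $\C_-$, so $\nu_N$, $\sigma_N$ and $e_N$ are bounded. The limit is of hard type: $\sigma$ comes from the poles tending to $0$, and $\tau$ from those tending to $\infty$.

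All singularities of a soft function are simple poles with negative residue. If a hard function had at most such a pole at $-c_0$, then $\sigma$ would vanish, only finitely many $\alpha_j$ would be at most $1$, and $\Im h\le0$ would hold on $\C_-$. This is impossible. Hence $W$ determines the type, and $c_0$ in the hard case. It follows that, along the whole sequence, $|c|\to\infty$ in the soft case, $c\to c_0$ in the hard case, and $h_N\to h$ locally uniformly away from the singularities of $h$.

For the converse we use the following consequence of the theorems of Hurwitz and Vitali and of the uniqueness of $\omega(z)$:
\begin{quote}
$(*)$ If $h_N\to h$ locally uniformly on $\C_-$, where $h$ is non-constant and takes a value in $\C_+$, then $W_N$ converges to an inverse of $h$.
\end{quote}
A soft $h$ is a limit of functions $\sum(\alpha_j-w)^{-1}-tw-e$ with a finite sum. Indeed, up to affine terms, $m$ poles at $(m/p)^{1/3}$ produce $pw^2$ as $m\to\infty$, and $m$ poles at each of $\pm(2m/\mu)^{1/4}$ produce $\mu w^3$. Since $h$ takes a value in $\C_+$, we have $t>0$ eventually. The term $-tw$ is the limit of $N/(w+c)-N/c$ with $c=\sqrt{N/t}$, and the poles $a_j=c+\alpha_j$ are positive for large $N$. For a hard $h$, truncate the sums and use $m$ poles at $\sigma'/m$ and $m$ poles at $\sqrt{m/\tau'}$, with $\sigma'\downarrow\sigma$ and $\tau'\downarrow\tau$. A diagonal extraction finishes the proof. \qed

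\subsection{Proofs of the corollaries, given Theorems \ref{th:ll} and \ref{th:main}}

\begin{proof}[Proof of Corollary \ref{cor:sine}]
Rescale so that $y=1$, and take $c=\Re\omega(E)$. Lemma \ref{lem:taylor} with $\eta=0$ gives
\[
h_N(w)=h_N'(-i)(w+i)\big(1+O(|w+i|)\big),\qquad |w+i|\le1/2 .
\]
Since $|h_N'(-i)|\to\infty$, Rouch\'e's theorem shows that $W_N\to-i$. In the particular case, the equation $E\omega=N-n+\sum a_jb_j$ shows that $\omega(E)$ is bounded in the original scale. Then \eqref{key} gives $y^2|g'(\omega(E))|\ge Ny^4/C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
The coefficient of $w^3$ in \eqref{softrep} is $\sum(a_j/c)^2\alpha_j^{-4}$, and it is bounded by assumption. The terms of higher order are therefore $O(1/\min|\alpha_j|)$ on compact sets. So $h_N\to w^2$ in (a) and $h_N\to w^3-\tau w$ in (b). By $(*)$ the window has a profile, which satisfies \eqref{C1} and \eqref{C2}. It now suffices to identify the limit in one Gaussian example. For (a) take $\Sigma=I$ \cite{So}. For (b) take a regular cusp of a population with two distinct eigenvalues, vary $n/N$ by a multiple of $N^{-1/2}$ to reach the given $\tau$, and apply the Pearcey theorem of \cite{HHN2}.
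\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:new}]
The function $h_\gamma$ is soft, with poles $\pm\alpha_j$. Comparison with an integral gives $-ih_\gamma(-iy)\asymp y^\gamma$ as $y\to\infty$. So $h_\gamma$ arises from a profile with $iW(i\eta)\asymp\eta^{1/\gamma}$. By Theorem \ref{th:ll}, the limit $S$ of $S_N$ satisfies $S(i\eta)-W(i\eta)\to0$ in probability. In particular $S$ has no linear term, and its poles $\zeta_k$ satisfy $\sum\eta/(\zeta_k^2+\eta^2)\asymp\eta^{1/\gamma}$ in probability. The exponent is invariant under affine maps.
\end{proof}

\section{Resolvent estimates and exchange of a column}\label{sec:res}

\subsection{Preparation}

Let $A=\diag(a_j)$ and
\[
\bG=(z-M)^{-1},\qquad\bR=(A-X^*X/z)^{-1}=\Sigma+\Sigma X^*\bG X\Sigma,\qquad r_j=\bR_{jj}.
\]
A superscript $(J)$ deletes the columns in $J$, and $[I]$ deletes the rows in $I$. Let $\bv_i$ be the $i$th row of $X$, let $X_J$ consist of the columns in $J$, and put $Q_J=X_J^*\bG^{(J)}X_J$ and $q_j=Q_{\{j\}}$. On a square matrix, a subscript $J$ denotes the principal submatrix. Schur's formulas give
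\begin{gather}
s=\frac Nz+\partial_z\log\det(A-X^*X/z)=s^{(J)}+\partial_z\log\det(A_J-Q_J),\qquad\bR_J=(A_J-Q_J)^{-1},\label{schur}\\
1/\bG_{ii}=z-\bv_i\bR^{[i]}\bv_i^*,\qquad\bG_{ik}=\bG_{ii}\bG^{[i]}_{kk}\,\bv_i\bR^{[ik]}\bv_k^*\quad(i\ne k).\label{rows}
\end{gather}
In particular,
\begin{equation}\label{ward0}
\partial_{a_j}s=r_j',\qquad\sum_ja_jr_j=zs-N+n .
\end{equation}

From now on the poles may lie anywhere in $\R\cup\{\infty\}$. By \eqref{schur}, $s$ is almost surely continuous in the poles as long as at most $N$ of them vanish. A pole at $\infty$ is an absent column. A pole at $0$ compresses the rest of $M$ to the orthogonal complement of its column. For Gaussian entries this has the same effect in law as deleting that column and one row. Our estimates are proved for non-zero poles and extend by continuity.

If $f$ is a real constant plus the Cauchy transform of a positive measure, then for $z\in\C_+$, $u\notin\R$ and $k\ge1$,
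\begin{equation}\label{harnack}
|f^{(k)}(z)|\le\frac{k!\,|\Im f(z)|}{(\Im z)^k},\qquad|f(u)-f(z)|+|\Im f(u)|\le C|\Im f(z)|,
\end{equation}
where $C$ depends only on $(u-\Re z)/\Im z$. This applies to $s$ and to the quadratic forms of $\bG$, $\bR$ and $Q_J$. Applied to $q_j$ and $\bG_{ii}$, it shows that deleting one column or row changes $s(z)$ by at most $1/\Im z$.

In this section the real coordinates of $X$ need only be independent and centred, with variance $1/\beta$ and with densities and moments bounded by fixed constants. We use two standard facts about a vector $\bx$ with such coordinates:
\begin{itemize}
\item $\|\bx^*B\bx-\Tr B\|_{L^p}\le C_p\|B\|_{\rm HS}$ for every deterministic $B$ \cite[Lemma B.26]{BS};
\item the projection of $\bx$ on any $m$-dimensional subspace has density at most $C^m$ \cite[Theorem 1.1]{RV}.
\end{itemize}

\begin{lemma}\label{lem:ball}
Let $B\ge0$ have eigenvalues $d_1\ge d_2\ge\cdots$, and let $\Tr_mB=\sum_{k>m}d_k$. If $m>2p$, then $\E|B^{1/2}\bx-\mathbf u|^{-2p}\le C_m(\Tr_mB)^{-p}$ for every vector $\mathbf u$.
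\end{lemma}

\begin{proof}
We may assume $\mathbf u=B^{1/2}\bx_0$. Grouping the eigenvalues in blocks of $m$ gives $B\ge\sum_ld_{lm}\Pi_l$, with projections $\Pi_l$ of rank $m$ and $m\sum_ld_{lm}\ge\Tr_mB$. The density bound gives $\E|\Pi_l(\bx-\bx_0)|^{-2p}\le C$. Conclude by the convexity of $t\mapsto t^{-p}$.
\end{proof}

\subsection{The trace of the resolvent controls its entries}

Fix $z$ with $\Im z=1$ and any $\omega\in\C_-$. We write $Y\prec B$ if, for all $p$ and all $\theta<1$,
\[
\big\|Y\mathbf 1_{|s(z)-\omega|\le\theta y}\big\|_{L^p}\le C_{p,\theta}B\qquad\text{whenever }y\ge K_{p,\theta}.
\]
By increasing $\theta$, a bound proved for a matrix with boundedly many rows and columns deleted may be used for the full matrix.

\begin{lemma}\label{lem:apriori}
(a) For sets $J$ of bounded size and $j\ne l$,
\begin{gather*}
\|Q_J-\omega\|\prec y,\qquad\|\bR_J\|\le\|(\Im Q_J)^{-1}\|\prec1/y,\\
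r_j\prec|b_j|,\qquad\Im r_j\prec y|b_j|^2,\qquad\bR_{jl}\prec y|b_jb_l| .
\end{gather*}
These bounds hold conditionally on the other columns, on the event $|s^{(J)}(z)-\omega|\le\theta y$.

(b) Let $T=Ny/|\omega|^2$ and assume that
\begin{equation}\label{bal}
1+y\sum_j|b_j|^2\asymp T .
\end{equation}
Then $\bG_{ii}\prec|\omega|/N$, $\Im\bG_{ii}\prec y/N$, and $\bG_{ik}\prec y/N$ for $i\ne k$.
\end{lemma}

By \eqref{imag}, condition \eqref{bal} holds when $g(\omega)=z$. For large $y$ it survives the deletion of boundedly many rows and columns.

\begin{proof}
(a) The matrix $B=\bG^{(J)*}\bG^{(J)}$ satisfies $0\le B\le1$ and $\Tr B=|\Im s^{(J)}|\asymp y$. This gives the bound on $Q_J-\omega$. We have $-\Im Q_J=X_J^*BX_J$. Each diagonal entry of its inverse is $1/(\bx_j^*B'\bx_j)$, where $B'$ is independent of $\bx_j$, $0\le B'\le B$, and $B-B'$ has rank less than $|J|$. Lemma \ref{lem:ball} gives the second bound. With $D=\diag(b_j)_{j\in J}$ and $V=Q_J-\omega$, the others follow from
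\[
\bR_J=D+DVD+DV\bR_JVD,\qquad\Im r_j=|r_j|^2\Im q_j .
\]

(b) By (a), $\|\bR\|_{\rm HS}\prec T$ and $\Im\Tr\bR\prec T$, and likewise with rows deleted. Put $Z_i=1/\bG_{ii}-(z-\Tr\bR)$ and $I_i=\Im(1/\bG_{ii})$. Since $\bR-\bR^{[i]}$ has rank one, \eqref{rows} gives $Z_i\prec T$ and $I_i\prec T$. We claim that
\begin{equation}\label{lower}
1/I_i\prec1/T .
\end{equation}
We have $I_i=1+\bv_iB\bv_i^*$ with $B=-\Im\bR^{[i]}\ge0$, so we may assume $y\sum|b_j|^2\ge1$. By Lemma \ref{lem:ball} it suffices to show $1/\Tr_mB\prec1/T$ for each $m$. The sum of the principal minors of order $m+1$ is an elementary symmetric function of the eigenvalues, so
\[
\sum_{|J|=m+1}\det B_J\le(\Tr B)^m\,\Tr_mB .
\]
With row $i$ deleted, $\det B_J=\det(-\Im Q_J)\,|\det D|^2/|\det(1-DV)|^2$. Hence $1/\det B_J\prec1/w_J$, where $w_J=\prod_{j\in J}y|b_j|^2$. Each $y|b_j|^2$ is at most $1/y$ while their sum is at least $1$, so $\sum_Jw_J\asymp T^{m+1}$. By convexity,
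\[
\Big(\sum_J\det B_J\Big)^{-1}\le\Big(\sum_Jw_J\Big)^{-2}\sum_J\frac{w_J^2}{\det B_J}\prec T^{-m-1}.
\]
Since $\Tr B\prec T$, this proves \eqref{lower}. In particular $\bG_{ii}\prec1/T$.

Summing $1=(z-\Tr\bR+Z_k)\bG_{kk}$ over $k$ and eliminating $z-\Tr\bR$ gives
\[
\bG_{ii}=\frac sN+\frac{\bG_{ii}}N\Big(\sum_kZ_k\bG_{kk}-Z_is\Big).
\]
Since $\sum_k|\bG_{kk}|^2I_k=|\Im s|\prec y$, the Cauchy--Schwarz inequality and \eqref{lower} give
\[
\sum_kZ_k\bG_{kk}\prec(yNT)^{1/2}=T|\omega| .
\]
Also $Z_is\prec T|\omega|$. Thus $\bG_{ii}\prec|\omega|/N$. Finally, $|\Im\bG_{ii}|=|\bG_{ii}|^2I_i$ and the second formula in \eqref{rows} are both $\prec T|\omega|^2/N^2=y/N$.
\end{proof}

\subsection{Exchange of a column}

An \textbf{observable} is a smooth function $F$ of finitely many of the variables $s^{(k)}(u)$, with $u\in\C_+$ and $k\ge0$. In the next lemma the constant may depend on these $k$ and on $u-\Re z$.

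\begin{lemma}\label{lem:swap}
Let $\Im z=1$ and $y\ge K_p$, and assume \eqref{bal}. Suppose that the derivatives of $F$ of orders $1$ to $6$ are bounded by $\delta$ and vanish unless $s(z)\in\mathcal K$, where $\mathcal K$ lies in the disc of centre $\omega$ and radius $y/2$. Change the law of the coordinates of $\bx_j$, altering their third and fourth moments by at most $d$. Then $\E F$ changes by at most
\[
C\delta\,(d+N^{-1/2})\,\frac{|\omega b_j|^2}N\Big(y|b_j|+\frac y{|\omega|}\Big)\,\p\big(\operatorname{dist}(s^{(j)}(z),\mathcal K)\le1\big)^{1-1/p}.
\]
\end{lemma}

When $g(\omega)=z$, the weights $|\omega b_j|^2/N$ have sum at most $1$, by \eqref{imag}.

\begin{proof}
Given the other columns, $F$ is an even function of $\bx_j$. Let $\partial_i$ denote derivatives in its real coordinates. Replace the coordinates one at a time, expanding to fifth order at zero. The $i$th step costs at most
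\[
C\big(d\,|\E\partial_i^3F|+d\,\E|\partial_i^4F|+\E|\partial_i^5F|\big).
\]
When the $i$th coordinate is zero, $\partial_i^3F$ is odd in the others. So $2\E\partial_i^3F$ is the change in its expectation when all these are negated. Negation preserves the first two moments, and a second replacement gives $|\E\partial_i^3F|\le C\sum_{k\ne i}\E|\partial_i^3\partial_k^3F|$.

In the remainders, one or two coordinates are frozen at intermediate values. Lemma \ref{lem:apriori}(a) for $J=\{j\}$ remains valid, with constants polynomial in these values, because $\|\bG^{(j)}\|\le1$ and Lemma \ref{lem:ball} allows a shift. All the derivatives vanish outside the event in the statement, and we use H\"older's inequality on that event.

By \eqref{schur}, $s=s^{(j)}+\partial_u\log(a_j-q_j)$. The coordinate derivatives of the logarithm are polynomials in quantities of three kinds,
\[
e_1=r_j\partial_iq_j,\qquad e_2=r_j\partial_i^2q_j,\qquad e_3=r_j\partial_i\partial_kq_j\quad(i\neq k).
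\]
Note that $e_3=0$ if $i$ and $k$ are the two real coordinates of one complex entry. Put $\eps=|\omega b_j|/N$ and $\vartheta=y|b_j|+y/|\omega|\le2$. Lemma \ref{lem:apriori}, \eqref{harnack} and the identity $\sum_k|\bG_{ik}|^2=|\Im\bG_{ii}|$ give
\[
e_1\prec|b_j|\sqrt{y/N},\qquad e_2\prec\eps,\qquad e_3\prec y|b_j|/N,
\]
and the same bounds for their $u$-derivatives. Thus $e_1\prec\vartheta N^{-1/2}$, and $e_1^2,\,e_3\prec\vartheta\min(\eps,1/N)$. The $u$-derivatives of $e_2$ are even $\prec\vartheta\eps$, because those of $r_j$ and $\bG_{ii}^{(j)}$ are bounded by their imaginary parts.

Each term of $\partial_i^4F$ contains either two factors $e_1$, or two factors $e_2$ of which at least one is differentiated in $u$. Each term of $\partial_i^5F$ contains a factor $e_1$. Each term of $\partial_i^3\partial_k^3F$ contains at most two factors $e_2$. Therefore
\[
\partial_i^4F\prec\delta\vartheta\eps^2,\qquad\partial_i^5F\prec\delta\vartheta\eps^2N^{-1/2},\qquad\partial_i^3\partial_k^3F\prec\delta\vartheta\eps^2N^{-1}.
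\]
Summing over $i$ and $k$ proves the lemma.
\end{proof}

\section{The local law: Proof of Theorem \ref{th:ll}}\label{sec:ll}

Until Section \ref{sec:llgen} the entries are Gaussian.

\subsection{Preparation: an exact identity}

For an observable $F$, we regard the conjugate of $s^{(k)}(u)$ as the variable $s^{(k)}(\bar u)$ and use Wirtinger derivatives. For $f$ holomorphic on $\C\setminus\R$, put
\[
dF[f]=\sum_{u,k}\frac{\partial F}{\partial s^{(k)}(u)}f^{(k)}(u),\qquad f_v(u)=\partial_u\frac{f(v)-f(u)}{v-u},
\]
where the sum runs over both half-planes. A \textbf{form} $\Omega$ is a finite sum of functionals $f\mapsto Ff^{(k)}(v)$, with $F$ an observable and $v\notin\R$. We write $\pair\Omega f=\E\,\Omega(f)$. Define a linear operator $\cD$ on forms: if $\Omega(f)=Ff^{(k)}(v)$, then
\begin{equation}\label{D}
\cD\Omega(f)=\partial_v^k\Big\{F\cdot\big(s(v)f(v)+(1-\tfrac2\beta)f'(v)\big)+\tfrac2\beta\,dF[f_v]\Big\},
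\end{equation}
where $\partial_v$ does not act on $F$. No new points appear, and $\pair{\cD\Omega}1=\pair\Omega s$.

\begin{lemma}\label{lem:ibp}
For every form $\Omega$ and every $j$, we have $\pair{(a_j-\cD)\Omega}{r_j}=\pair\Omega1$.
\end{lemma}

\begin{proof}
It suffices to take $\Omega(f)=Ff(v)$ and then differentiate in $v$. Drop the index $j$ on $a$, $q$, $r$ and condition on the other columns. Then $q(u)=\sum_i\chi_i/(u-x_i')$, where the $x_i'$ are the eigenvalues of $M^{(j)}$ and the $\chi_i$ are independent gamma variables of shape $\beta/2$ and mean one. They satisfy $\E[(\chi-1)\varphi(\chi)]=\frac2\beta\E[\chi\varphi'(\chi)]$. With $\nabla=\sum_i\frac{\chi_i}{v-x_i'}\partial_{\chi_i}$ we obtain
\[
\E\big[(q-s^{(j)})(v)\,r(v)F\big]=\tfrac2\beta\,\E\big[\nabla(r(v)F)\big].
\]
All terms are polynomially bounded in $X$. From $r=1/(a-q)$ and $s=s^{(j)}-q'r$, we get $(q-s^{(j)})r=ar-1-sr-r'$. From $\nabla q(u)=-(q(v)-q(u))/(v-u)$, we get $\nabla r(v)=-r'(v)$ and $r(v)\nabla s(u)=r_v(u)$. Substitution gives the claim.
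\end{proof}

For a rational function $\Psi(w)=P(w)+\sum_jc_j/(a_j-w)$, with $P$ a polynomial, set
\[
[\Psi]\Omega=\pair{P(\cD)\Omega}1+\sum_jc_j\pair\Omega{r_j}.
\]
By exchangeability this is well defined even when poles coincide. Lemma \ref{lem:ibp} and \eqref{ward0} say that, for any constant $z$,
\begin{equation}\label{ward}
[w\Psi]\Omega=[\Psi]\cD\Omega,\qquad[w(g(w)-z)]\Omega=\pair\Omega{(\,\cdot-z)s}.
\end{equation}

\subsection{Step 1: A bound on the event that $s$ is close to $\omega$}

\begin{lemma}\label{lem:static}
There is an absolute $\eps_0\in(0,1/4)$ with the following property. For real poles, $\omega\in\C_-$, $z=g(\omega)$, $\eta=\Im z>0$ and $\Delta=s(z)-\omega$,
\[
\E\big[|\Delta|^p;\ |\Delta|\le\eps_0y\big]\le C_p\eta^{-p}.
\]
\end{lemma}

\begin{proof}
Rescale so that $\eta=1$. We may assume that $y$ is large in terms of $p$. Let $\rho=(1+|\Delta|^2)^{1/2}$ and $m_p(\eps)=\E[\rho^p;\,|\Delta|\le\eps y]$. By induction it suffices to prove $m_p(\eps)\le Cm_{p-1}(\eps')$ for integers $p\ge1$ and $\eps<\eps'\le2\eps_0$.

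Let $0\le\chi\le1$ be smooth, equal to $1$ on the disc of radius $\eps$ and supported in the disc of radius $(\eps+\eps')/2$. Put
\[
F=\bar\Delta\rho^{p-2}\chi(\Delta/y),\qquad\Phi=F\Delta\ge0,\qquad\Omega(f)=Ff(z),\qquad\cL=\cD-\omega .
\]
For $f=(\,\cdot-z)s$ we have $f(z)=0$, $f'(z)=s(z)$ and $f_z=s'$. So \eqref{ward} applied to $\cD\Omega$, together with \eqref{taylor}, gives
\begin{equation}\label{static}
\kappa\,\E\Phi+\kappa'\pair{\cL^2\Omega}1+\sum_ja_j^2b_j^3\pair{\cL^3\Omega}{r_j}=\E\big[(1-\tfrac2\beta)Fs(z)+\tfrac2\beta dF[s']\big].
\end{equation}
The right side is at most $C|\omega|m_{p-1}(\eps')$, and $|\omega|\le|\kappa|$ by \eqref{key}.

Say that a form has size $B$ if its coefficients vanish off the support of $\chi(\Delta/y)$ and are $O(B\rho^{p-1})$ there, together with their derivatives. On that support, $s(z)-\omega$, $s(\bar z)-\omega$ and the derivatives of $s$ at $z$ and $\bar z$ are $O(y)$. Thus $\cL$ multiplies sizes by $y$. By \eqref{D} and induction on $m$,
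\[
\cL^m\Omega(f)=F\Delta^mf(z)+\Theta_m(f),\qquad\text{with $\Theta_m$ of size }y^{m-1}.
\]
Since $|s-s^{(j)}|\le1$, the conditional form of Lemma \ref{lem:apriori}(a) gives, for $\varphi\ge0$ supported in the disc of radius $y/2$,
\begin{equation}\label{decouple}
\E\big[\varphi(\Delta)|r_j(z)|\big]\le C_0|b_j|\,\E\sup_{|u|\le2}\varphi(\Delta+u),
\end{equation}
with $C_0$ absolute. For $\varphi=\Phi$, the last expectation is at most $\E\Phi+Cm_{p-1}(\eps')$.

Now use $|F\Delta^m|\le(2\eps_0y)^{m-1}\Phi$, $|\kappa'|\le2|\kappa|/y$ and $\sum a_j^2|b_j|^4\le|\kappa|/y^2$ in \eqref{static}. After division by $|\kappa|$,
\[
\E\Phi\le C_1\eps_0\,\E\Phi+Cm_{p-1}(\eps'),
\]
with $C_1$ absolute. Choose $\eps_0\le1/(2C_1)$. Since $\rho^p\chi=\Phi+\rho^{p-2}\chi$, the claim follows.
\end{proof}

\subsection{Step 2: Continuity along a characteristic}

Let $\omega=\omega(z)$ and $K=\eta y$. We show that
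\begin{equation}\label{dyn}
\p(|\Delta|>\eps_0y)\le C_pK^{-p}.
\end{equation}
We may assume that $K$ is large. Start with all poles at $\infty$. Move them one after another to their positions, each on its own side of $\Re\omega$. Keep $\omega$ fixed, and let $z=g(\omega)$ move with the model. Initially $M=0$ and $\Delta=0$. By \eqref{imag}, $\Im z$ decreases. Let $\eta_j$ be its value after the $j$th move, so that $\eta_n=\eta$ and $\eta_{j-1}-\eta_j=y|b_j|^2\le1/y\le\eta_j$.

Let $F=\chi(\Delta/y)$, where $0\le\chi\le1$ now equals $1$ on the disc of radius $\eps_0/4$ and vanishes outside the disc of radius $\eps_0/2$. Let $a$ be the moving pole, with associated $b$ and $r$. Then $\partial_a\Delta=r'(z)-b^2s'(z)$. With $\Omega(f)=(\partial F/\partial\Delta)f'(z)$, Lemma \ref{lem:ibp} gives
\[
\pair\Omega r=b\pair\Omega1+b^2\pair{\cL\Omega}1+b^2\pair{\cL^2\Omega}r=b^2\pair\Omega s+b^2\pair{\cL^2\Omega}r .
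\]
Hence $\partial_a\E F=2\Re\big(b^2\pair{\cL^2\Omega}r\big)$. When $\Im z=1$, the coefficients of $\cL^2\Omega$ are $O(y)$ and are supported where $\chi$ is not constant. By \eqref{decouple}, scaling and Lemma \ref{lem:static}, during the $j$th move
\[
|\partial_a\E F|\le C\frac{y|b|^3}{\Im z}\,\p\big(\eps_0y/8\le|\Delta|\le\eps_0y\big)\le C_p\frac{y|b|^3}{\eta_j}(y\eta_j)^{-p}.
\]
The integral of $|b|^3$ over this move is at most $C|b_j|^2$. Therefore
\[
1-\E F\le C_p\sum_j\frac{\eta_{j-1}-\eta_j}{\eta_j}(y\eta_j)^{-p}\le C_pK^{-p},
\]
which proves \eqref{dyn}. With Lemma \ref{lem:static} we obtain, for every $p$,
\begin{equation}\label{tail}
\p(\eta|\Delta|>t)\le C_pt^{-p},\qquad0<t\le K/2 .
\end{equation}

\subsection{Step 3: General entries and conclusion}\label{sec:llgen}

Take $\eta=1$. Let $P(t)$ be the maximum of $\p(|\Delta|>t)$ over the matrices in which each column is either Gaussian or has the given law. Apply Lemma \ref{lem:swap} to $F=\chi(\Delta/t)$, where $\chi=1$ on the disc of radius $1/2$ and $\chi=0$ outside the unit disc. Summing over the columns and using \eqref{tail} gives, for large $t\le K/2$,
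\[
P(t)\le C_pt^{-p}+C_pt^{-1}P(t/4)^{1-1/p}.
\]
A bound $P(t)\le Ct^{-\theta}$ with $\theta<p$ thus improves to the exponent $1+(1-1/p)\theta$. Starting from $\theta=0$, the exponents tend to $p$. So \eqref{tail} holds under Assumption \ref{ass}.

It remains to remove the restriction on $t$. For $t\le10K$, use \eqref{tail} at $K/2$. For $t\ge10N$ the probability is zero. Otherwise choose $z'=\Re z+i\eta'$ with $\eta'>\eta$ and $K':=\eta'|\Im\omega(z')|=t/10$. Since $|z-x|\ge(\eta/\eta')|z'-x|$ for real $x$, both $f=s$ and $f=\omega$ satisfy
\[
\eta|f(z)-f(z')|\le\eta'|\Im f(z')| .
\]
So $\eta'|s(z')-\omega(z')|\le K'/2$ implies $\eta|\Delta|\le3K'<t$. By \eqref{tail} at $z'$, this fails with probability at most $C_pt^{-p}$. Theorem \ref{th:ll} follows. \qed

\section{Soft and hard profiles: Proof of Theorem \ref{th:main}, first part}\label{sec:sing}

\subsection{Preparation}

We take $\ell=1$, write $S=S_N$, and use the variable $\zeta=z-E$. Fix $\eta_*$ such that $\eta_*|\Im W(i\eta_*)|$ is large. A \textbf{test observable} is a fixed smooth function $F$ of finitely many values and derivatives of $S$ which vanishes unless
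\[
|S(i\eta_*)-W(i\eta_*)|\le\tfrac14|\Im W(i\eta_*)|.
\]
Write $U=\E F$. By Theorem \ref{th:ll} and Montel's theorem, $(S_N)$ is tight. By Theorem \ref{th:ll} and \eqref{C1}, a cutoff of this kind equals $1$ with probability close to one when $\eta_*$ is large. So it suffices to prove that, for each test observable, $U$ has a limit depending only on $\beta$ and $W$.

On the support of $F$, the values and derivatives of $S$ at fixed points are bounded, by \eqref{harnack}. Moreover Lemma \ref{lem:apriori}(a) applies there, after rescaling, with reference point $c+W(i\eta_*)$. This holds for \emph{every} choice of $N$, $E$, $c$ and the poles, so we may deform the model freely. From now on constants depend on $F$. For $|\alpha_j|\ge1$ we write $\xi_j=1/\alpha_j$.

\begin{lemma}\label{lem:move}
Under Assumption \ref{ass} we have $|\partial_EU|+|\partial_{a_j}U|\le C$, and the following hold.
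\begin{itemize}
\item[(a)] Moving some poles $a_j\in[0,\eps]$ to positions $a_j'\in[0,\eps]$ changes $U$ by at most
\[
C\Big|\sum(a_j-a_j')\Big|+C\eps\sum|a_j-a_j'| .
\]
\item[(b)] Replacing a family of poles with $|\xi_j|\le1$ by another with $|\xi_l'|\le1$, and $E$ by $E-\sum\xi_j+\sum\xi_l'$, changes $U$ by at most
\[
C\Big|\sum\xi_j^2-\sum\xi_l'^2\Big|+C\sum|\xi_j|^3+C\sum|\xi_l'|^3 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $\partial_ES=S'$, $\partial_{a_j}S=r_j'$ and $\partial_{a_l}r_j=-\bR_{jl}\bR_{lj}$. So the first derivatives of $U$, and its second derivatives in the poles, are bounded. As $U$ is symmetric in the poles, $|\partial_{a_j}U-\partial_{a_l}U|\le C|a_j-a_l|$. Integration along the segment gives (a).

For (b), regard $U$ as a function of the $\xi$'s of both families, with $E-\sum\xi$ held fixed. For $|J|=2$ and $\Xi=\diag(\xi_j)_{j\in J}$,
\[
S=S^{(J)}+\partial_\zeta\log\det\big(1-\Xi(Q_J-c)\big),\qquad\big(1-\Xi(Q_J-c)\big)^{-1}=1+\bR_J(Q_J-c).
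\]
So the derivatives of $U$ of order at most three in any two of the $\xi$'s are bounded. At $\xi_j=0$ we have $\partial_{\xi_j}S=S'-q_j'$, which has conditional mean zero. Hence $\partial_{\xi_j}U=0$ there. By symmetry, $\partial_{\xi_j}U=\xi_jV+O(\xi_j^2)$, where $V$ is the second derivative at $0$ in the parameter of one extra column. This $V$ is bounded and does not depend on $j$. Now integrate along the path $(\sqrt{1-t}\,\xi_j,\sqrt t\,\xi_l')$, $0\le t\le1$.
\end{proof}

\subsection{Soft profiles, Step 1: Elementary deformations}

The entries are Gaussian in Steps 1 and 2. Put
\[
\cL=\cD-c,\qquad\Omega(f)=dF[f'],\qquad V_k=\pair{\cL^k\Omega}1 .
\]
The coefficients of $\cL^k\Omega$ are test observables. So $V_0=0$, each $V_k$ is the expectation of a test observable, and $|\pair{\cL^k\Omega}{r_j}|\le C/(1+|\alpha_j|)$. In the brackets $[\,\cdot\,]$ we now use the local variable $w$, which corresponds to $\cL$. Since $\partial_{\alpha_j}U=\pair\Omega{r_j}=[(\alpha_j-w)^{-1}]\Omega$, expansion in $w$ gives
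\begin{equation}\label{def1}
\partial_EU=V_1,\qquad\partial_{\xi_j}U=-\sum_{k=1}^4V_k\xi_j^{k-1}+O(\xi_j^4).
\end{equation}
Let $|c|\ge1$. A model with $N$ rows is the same as one with $N+1$ rows and an extra pole at $a=0$, that is, at $\xi=-1/c$. Move this $\xi$ to $0$ with $E-\xi$ fixed. During the move $V_2$ changes by $O(1/|c|)$, so \eqref{def1} gives
\begin{equation}\label{def2}
U(N+1,E+1/c)-U(N,E)=\frac{V_2}{2c^2}+O(|c|^{-3}).
\end{equation}

The last deformation sends $c$ away. Split the poles into a set $I$ of \emph{near} poles and a set of \emph{far} poles with $|\alpha_j|\ge1$. Write, near $w=0$,
\[
h^{\rm far}(w)=\frac N{w+c}-E+\sum_{\rm far}\frac1{\alpha_j-w}=\sum_{k\ge1}p_kw^{k-1}.
\]

\begin{lemma}\label{lem:zoom}
Replace $h^{\rm far}(w)$ by $\theta h^{\rm far}(\theta w)$; that is, divide $c$ and the far $\alpha_j$ by $\theta$ and multiply $E$ by $\theta$. Keep the near $\alpha_j$ fixed. Then, at $\theta=1$,
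\[
\partial_\theta U=-\sum_{k=1}^4p_kV_k+O\Big(\frac{1+|I|+\sum_{k\le4}|p_k|}{|c|}+\sum_{\rm far}\frac{a_j^2}{c^2|\alpha_j|^5}\Big).
\]
\end{lemma}

\begin{proof}
If the near $\alpha_j$ were also divided by $\theta$, then $S(\zeta)$ would become $\theta^{-1}S(\zeta/\theta)$. Hence
\begin{equation}\label{dil}
-\partial_\theta U=\pair\Omega{\zeta S}-\sum_{j\in I}\alpha_j\pair\Omega{r_j}.
\end{equation}
In local variables, \eqref{ward} reads $[(1+w/c)h_N]\Theta=\pair\Theta{\zeta(1+S/c)}$. Take $\Theta=(1+\cL/c)\cL\Omega$. As $\Omega$ annihilates constants, \eqref{D} gives $\pair{\cL\Omega}\zeta=\pair\Omega{\zeta S}$. Thus
\[
\pair\Omega{\zeta S}=[w(1+w/c)^2h_N]\Omega+O(1/|c|).
\]
A near pole contributes $\pair\Theta{r_j}=\alpha_j\pair\Omega{r_j}+O(1/|c|)$ to the bracket, which cancels its term in \eqref{dil}. For the rest,
\[
(1+w/c)^2h^{\rm far}(w)=\Pi(w)+\sum_{\rm far}\frac{a_j^2}{c^2}\,\frac{w^4}{\alpha_j^4(\alpha_j-w)},
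\]
where $\Pi$ is the Taylor polynomial of degree three. Its coefficients are $p_k+O(\sum_{l\le4}|p_l|/|c|)$. The lemma follows.
\end{proof}

\subsection{Soft profiles, Step 2: A path to a deformed Gaussian ensemble}

Fix $R>1$ such that $\pm R$ are not poles of $h$, and call $\alpha_j$ far if $|\alpha_j|>R$. By Section \ref{sec:class}, $|c|\to\infty$, the near poles converge, and $p_k\to\bar p_k$ for $k\le4$. The limits depend only on $W$ and $R$, and $\bar p_4\ge0$. By \eqref{fourth}, $\sum_{\rm far}a_j^2c^{-2}|\alpha_j|^{-5}\le C/R$.

We let $\theta$ decrease from $1$ to $0$. This multiplies $p_k$ by $\theta^k$, and we compensate with new poles and new rows. For a large integer $m$, add $3m$ poles, $m$ at each of
\[
\xi=\Big(\frac{(1-\theta^3)\bar p_3}m\Big)^{1/3},\qquad\xi=\pm\Big(\frac{(1-\theta^4)(\bar p_4+m^{-1/2})}{2m}\Big)^{1/4}.
\]
With sums over these new poles, put
\[
e=\sum\xi-(1-\theta)\bar p_1,\qquad t=\sum\xi^2-(1-\theta^2)\bar p_2,\qquad\nu=tc^2/\theta^2 .
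\]
Since $\sum\xi^2\ge m^{1/4}(1-\theta^4)^{1/2}$, we have $t>0$ for $\theta<1$ when $m$ is large. Consider the model with $N+\nu$ rows, third window parameter $c/\theta$, and function
\[
\theta h^{\rm far}(\theta w)+\nu\Big(\frac1{w+c/\theta}-\frac\theta c\Big)-e+\sum_{\rm near}\frac1{\alpha_j-w}+\sum\frac{\xi}{1-\xi w}.
\]
For non-integer $\nu$, define $U$ and $V_k$ by linear interpolation in $\nu$. At $\theta=1$ this is the original model.

Regard $U$ as a function of independent variables $\theta,\nu,e,\xi$. Apply Lemma \ref{lem:zoom}, counting the new poles as near. The deformation in that lemma is $\theta\partial_\theta+e\partial_e$. The far coefficients are $\theta p_1-e$, $\theta^2p_2-t$, $\theta^3p_3$ and $\theta^4p_4$, up to $O_{R,m}(\theta/|c|)$. With \eqref{def1} and \eqref{def2} we get $\partial_eU=V_1$ and
\[
\theta\partial_\theta U=tV_2-\sum_{k=1}^4\theta^kp_kV_k+O_{R,m}\Big(\frac\theta{|c|}\Big)+O\Big(\frac{\theta^5}R\Big),\qquad\partial_\nu U=\frac{\theta^2V_2}{2c^2}+O\Big(\frac{\theta^3}{|c|^3}\Big).
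\]
Along the path, $\theta^2c^{-2}d\nu=dt-2t\,d\theta/\theta$, so the terms $tV_2\,d\theta/\theta$ cancel. Up to the error terms,
\[
dU=-\sum_{k=1}^4\frac{V_k}k\,d\Big(\theta^kp_k+\sum\xi^k-e\mathbf 1_{k=1}-t\mathbf 1_{k=2}\Big).
\]
By construction, the total variation of the bracket is $|p_k-\bar p_k|$ for $k\le3$, and at most $|p_4-\bar p_4|+C_Rm^{-1/3}$ for $k=4$. The errors in \eqref{def1} integrate to $C\sum|\xi|^5\le C_Rm^{-1/4}$. The other errors integrate to $C/R+C_{R,m}/|c|$. Thus, uniformly in $\theta$, $U$ changes by at most
\begin{equation}\label{cost}
C/R+C_Rm^{-1/4}+o(1),\qquad N\to\infty .
\end{equation}

Now let $\theta\to0$ with $N$ fixed. The old far poles go to infinity, and by \eqref{def1} deleting them costs $o(1)$. We are left with a fixed number $n'$ of poles $A=c'+\Gamma$, where $c'=c/\theta$ and the diagonal matrix $\Gamma$ converges. The number $N'$ of rows satisfies $N'/c'^2\to t$, and the energy is $N'/c'+e+o(1)$, with $t$ and $e$ taken at $\theta=0$. By \eqref{schur},
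\[
s=\frac{N'-n'}z+\partial_z\log\det\frac{zA-X^*X}{c'} .
\]
By the central limit theorem, $(X^*X-N')/\sqrt{N'}$ tends to a GOE or GUE matrix $H$ with off-diagonal variance one. Whatever the sign of $c$, it follows that $S$ converges in law to
\begin{equation}\label{dbm}
-\frac{\zeta+e}t+\Tr\big(\zeta+e+t\Gamma-\sqrt t\,H\big)^{-1}.
\end{equation}
This depends on $N$ only through the near poles, which converge. So $U$ is within \eqref{cost} of a number that depends only on $\beta$, $W$, $R$ and $m$. Taking $R$ and then $m$ large proves the theorem for soft profiles and Gaussian entries.

\subsection{Soft profiles, Step 3: General entries}

By \eqref{imag}, $|\omega(E+i\eta)|^2/N\le|\Im W_N(i\eta)|/\eta$ for every $\eta$. So \eqref{C2} implies $c^2/N\to0$. Apply Lemma \ref{lem:swap} to every column, with $\omega=\omega(E+i\eta_*)$. The value of $U$ differs from the Gaussian one by at most
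\[
C\sum_j\frac{|\omega b_j|^2}N\Big(|b_j|+\frac1{|\omega|}\Big)\le C_R\frac{|\omega|^2}N+\frac CR+\frac C{|\omega|},
\]
where we have separated the boundedly many poles with $|\alpha_j|\le R$. Let $N\to\infty$ and then $R\to\infty$. This completes the soft case.

\subsection{Hard profiles}

Since $c$ converges, we may shift $S$ and assume $c=0$. Fix a small $\eps>0$ such that $\eps$ and $1/\eps$ are not poles of $h$. Call $a_j$ \emph{small} if $a_j<\eps$ and \emph{large} if $a_j>1/\eps$, and let $n_0$ be the number of small poles. The remaining poles converge. So do
\[
N-n_0,\qquad\sum_{\rm small}a_j,\qquad E-\sum_{\rm large}a_j^{-1},\qquad\sum_{\rm large}a_j^{-2}.
\]
Indeed, up to sign these are Laurent coefficients in $\eps<|w|<1/\eps$ of $h_N$ with the remaining poles subtracted. The limits depend only on $W$ and $\eps$, and the second and fourth are bounded uniformly in $\eps$.

\emph{Gaussian entries.} Take two models far along sequences with profile $W$. We transform the first into the second. Exchange the large poles by Lemma \ref{lem:move}(b), and adjust $E$ and the remaining poles. Next, add to the first model as many rows and poles at $0$ as the second has small poles; this does not change $U$. By Lemma \ref{lem:move}(a), move these to the small poles of the second model while sending the old small poles to $0$. Finally, delete the poles at $0$ and as many rows. Since $N-n_0$ is the same in both models, we have reached the second one. The total cost is $C\eps+o(1)$. So $U$ converges, and its limit depends only on $\beta$ and $W$.

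\emph{General entries.} We have $n_0=N+O_\eps(1)$. Move $m=\lceil1/\eps\rceil$ of the small poles to $m^{-1}\sum_{\rm small}a_j$, and the others to $0$. For small $\eps$, fewer than $N$ poles then vanish. By Lemma \ref{lem:move}(a) this costs $C\eps$, both for the given entries and for Gaussian ones.

In the new model, with $\omega=W(i\eta_*)$, the non-zero poles satisfy $\sum|b_j|^2\le C_\eps$, and those at $0$ contribute $N/|\omega|^2+O_\eps(1)$. So \eqref{bal} holds after rescaling. By Lemma \ref{lem:swap}, making the columns with $a_j\ne0$ Gaussian costs $C_\eps/N$. The other columns now only specify a subspace of fixed codimension, to which a rotationally invariant matrix is compressed. Their law is therefore irrelevant. Thus $U$ is within $C\eps+o(1)$ of its Gaussian value, and the hard case is proved.

\section{Flat profiles: Proof of Theorem \ref{th:main}, second part}\label{sec:flat}

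After adjusting $\ell$ and $c$, we may assume $\ell=1$ and $W=-i$. We use the following theorem of Bourgade and Huang, stated with our sign convention.

\medskip
\noindent\textbf{Theorem} (\cite[Theorem 1.5]{BH})\textbf{.} \emph{Let $\beta>0$ be rational. Let $-S$ be a random Nevanlinna function whose representing measure is a locally finite sum of unit masses and whose values have all moments. Put $Y=S^2+1+(1-\frac2\beta)S'$. Suppose that
\begin{equation}\label{loop}
\E\big[F\,Y(v)+\tfrac2\beta\,dF[S_v]\big]=0
\end{equation}
for every $v\notin\R$ and every finite product $F$ of values of $S$ on $\C\setminus\R$. Then the poles of $S$ form the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.}

\subsection{Step 1: Two reductions}

Let $\omega=\omega(E+i)$, so that $\omega-c\to-i$ and $|g'(\omega)|=1/|W_N'(i)|\to\infty$. Put $\Lambda=\sum a_j|b_j|^2$. We take the imaginary part and the derivative of $wg(w)=N-n+\sum a_j/(a_j-w)$ at $\omega$, and use \eqref{imag}. This gives
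\begin{gather*}
E=\Lambda+\frac{\Re\omega}y,\qquad\omega g'(\omega)=\sum_j a_j(b_j^2-|b_j|^2)-\frac{\bar\omega}y,\\
n-N=\sum_j a_j(a_j-2\Re\omega)|b_j|^2-\frac{|\omega|^2}y .
\end{gather*}
The poles are positive, so the second identity shows that $|\omega|=o(\Lambda)$. With $a_{\max}=\max a_j$, we get
\begin{equation}\label{flat}
E\sim\Lambda,\qquad1+|c|=o(E),\qquad|n-N|\le a_{\max}\Lambda+o(E^2).
\end{equation}

Fix $\eps\in(0,1/2)$. We claim that, at a cost $C\eps+o(1)$ in $U$ and without changing the profile, we can arrange that
\begin{itemize}
\item[(i)] $a_{\max}=o(E)$, and hence $|n-N|=o(E^2)$;
\item[(ii)] $X=\sqrt{1-\eps}\,X_0+\sqrt\eps\,X_1$, with $X_1$ Gaussian and independent of $X_0$.
\end{itemize}
Property (ii) is given by Lemma \ref{lem:swap} with $d=O(\eps)$, applied after (i).

For (i), let $J$ consist of the largest poles, as many as possible subject to $\alpha_j>0$ and $\sum_J\alpha_j^{-3}\le\eps$. Put
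\[
\tau=\eps+\sum_J\alpha_j^{-2},\qquad D=2|c|+\frac{1+\tau}\eps,\qquad m=\lceil\tau D^2\rceil .
\]
If the largest pole outside $J$ has $\alpha\ge1$, maximality gives $\alpha^{-3}+\tau/\alpha>\eps$. So all poles outside $J$ have $\alpha_j\le D$. Replace $J$ by $m$ poles at $\alpha=\sqrt{m/\tau}\in[D,2D]$. These correspond to positive $a$, and by Lemma \ref{lem:move}(b) the cost is $C\eps$.

The new function $\tilde h_N$ differs from $h_N$ by $O(\eps)$ near $-i$. So $\tilde h_N(W_N(\zeta))=\zeta+O(\eps)$ on each compact set for large $N$. By Rouch\'e's theorem the new $W_N(\zeta)$ tends to $-i$ when $\Im\zeta$ is large, and by Vitali's theorem it does so everywhere. Hence \eqref{flat} holds for the new model. In that model $a_{\max}\le3D$, and the new poles give $\Lambda\ge\tau D/C$. If $\tau\to\infty$, this proves (i). If $\tau$ is bounded, then $D\le C_\eps(1+|c|)=o(E)$. The claim follows by considering subsequences.

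As $\eps$ is arbitrary, it remains to prove convergence to $\mathrm{Sine}_\beta$ under (i) and (ii).

\subsection{Step 2: Monotonicity of the external force}

Write $X\Sigma^{1/2}=O_1\diag(\sigma)O_2^*$, with $\sigma_k=\sqrt{x_k}$. The $\min(n,N)$ non-zero eigenvalues have density proportional to
\[
\prod_{k<l}|x_k-x_l|^\beta\prod_kx_k^{\frac\beta2(|N-n|+1)-1}\,e^{\mathcal H(\sigma)} .
\]
Here $e^{\mathcal H(\sigma)}$ is the average, over $X_0$ and over Haar frames $O_1,O_2$, of
\[
\exp\Big(-\frac\beta{2\eps}\big\|O_1\diag(\sigma)O_2^*A^{1/2}-\sqrt{1-\eps}\,X_0\big\|_{\rm HS}^2\Big).
\]
An average of log-convex functions is log-convex. So $\mathcal H+\frac\beta{2\eps}a_{\max}|\sigma|^2$ is convex. It is also symmetric, so its partial derivatives are ordered like the $\sigma_k$.

Write the logarithmic derivative of the density in $x_k$ as $\beta\big(\sum_{l\ne k}(x_k-x_l)^{-1}-\pi_k\big)$, where the sum includes the zero eigenvalues. Then, for some constant $\gamma'$ with $|\gamma'|\le|N-n|+1$,
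\[
\tilde\pi_k:=\frac{\sigma_k}{\sqrt E}(\pi_k-c)=\frac1{\sqrt E}\Big(\frac{\gamma'}{\sigma_k}-c\sigma_k-\frac{\partial_{\sigma_k}\mathcal H}{2\beta}\Big).
\]
Let $\zeta_k=x_k-E$. If $\zeta_k<\zeta_l$ lie in a fixed compact set, then $\sigma_l-\sigma_k=O(E^{-1/2})$. By (i) and \eqref{flat},
\begin{equation}\label{mono}
\tilde\pi_k-\tilde\pi_l\ge-C\Big(\frac{|\gamma'|}{E^2}+\frac{|c|}E+\frac{a_{\max}}{\eps E}\Big)=-o(1).
\end{equation}

\subsection{Step 3: The loop equations}

For $\phi\in C_c^\infty(\R)$, let $\tilde\phi$ be a compactly supported extension to $\C$ with $\bar\partial\tilde\phi(u)=O(|\Im u|^3)$. Set
\[
I_\phi(f)=-\frac1\pi\int_\C\bar\partial\tilde\phi(u)f(u)\,d^2u,\qquad L_\phi=\sum_k\phi(\zeta_k)=I_\phi(S).
\]
For meromorphic $f$ with real poles of order at most two, $I_\phi(f)$ depends only on the principal parts: $(u-x)^{-1}$ contributes $\phi(x)$ and $(u-x)^{-2}$ contributes $\phi'(x)$. So $I_\phi(S')=-L_{\phi'}$, and for finite $N$,
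\[
I_\phi(S^2+1)=L_{\phi'}+2\sum_k\phi(\zeta_k)\Big(\sum_{l\ne k}\frac1{x_k-x_l}-c\Big).
\]
For a polynomial $F$ in values of $S$ and in statistics $L_\psi$, define
\[
\cA(\phi,F)=\E\Big[F\,I_\phi(Y)+\frac2\beta\sum_k\phi(\zeta_k)\,\partial_{\zeta_k}F\Big].
\]
We write $\cA_N$ for this quantity at finite $N$. With $\phi_N(\zeta)=\phi(\zeta)\sqrt{1+\zeta/E}$, integration by parts in the eigenvalues gives
\begin{equation}\label{ibp2}
\cA_N(\phi_N,F)=2\,\E\Big[F\sum_k\phi(\zeta_k)\tilde\pi_k\Big].
\end{equation}

Now let $S$ be a subsequential limit of $S_N$. By Theorem \ref{th:ll}, $\cA_N(\phi_N,F)\to\cA(\phi,F)$, and for $u\in\C_\pm$,
\begin{equation}\label{decay}
\|S(u)\pm i\|_{L^p}\le\frac C{|\Im u|},\qquad\|Y(u)\|_{L^p}\le\frac C{|\Im u|}+\frac C{|\Im u|^2}.
\end{equation}
Let $F\ge0$ be a polynomial in values of $S$. Let $\phi,\psi\ge0$, with the support of $\phi$ to the left of that of $\psi$. By \eqref{ibp2} and \eqref{mono},
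\[
\cA(\phi,FL_\psi)-\cA(\psi,FL_\phi)=\lim_N2\,\E\Big[F\sum_{k,l}\phi(\zeta_k)\psi(\zeta_l)(\tilde\pi_k-\tilde\pi_l)\Big]\ge0 .
\]
Take $\psi=T^{-1}\psi_0(\cdot/T)$, with $\psi_0$ supported in $[1,2]$ and $\int\psi_0=\pi$, and let $T\to\infty$. By \eqref{decay}, $L_\psi\to1$ and $I_\psi(Y)\to0$ in every $L^p$. The supports are disjoint, and $\partial_{\zeta_k}S(u)=O(T^{-2})$ on the support of $\psi$. Therefore $\cA(\psi,FL_\phi)\to0$ and $\cA(\phi,FL_\psi)\to\cA(\phi,F)$, so $\cA(\phi,F)\ge0$. Placing $\psi$ on the left gives the opposite inequality. By linearity and polarization, $\cA(\phi,F)=0$ for all $\phi$ and all polynomials $F$ in values of $S$.

Finally, take $\phi(x)=\chi_T(x)/(v-x)$, where $\chi_T=\chi(\cdot/T)$ and $\tilde\chi=1$ near $0$. Comparing principal parts, and then using the extension $\tilde\chi(u/T)$ and \eqref{decay}, we get in every $L^p$
\[
I_\phi(Y)=I_{\chi_T}\Big(\frac{Y(\cdot)-Y(v)}{v-\cdot}\Big)=Y(v)+O(1/T).
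\]
Moreover $\sum_k\phi(\zeta_k)\partial_{\zeta_k}S(u)\to\sum_k(v-\zeta_k)^{-1}(u-\zeta_k)^{-2}=S_v(u)$ by dominated convergence. So $\cA(\phi,F)=0$ becomes \eqref{loop} as $T\to\infty$.

By the theorem of Bourgade and Huang, the poles of $S$ form the $\mathrm{Sine}_\beta$ process. They determine $S$ up to a real affine function, which is fixed by $S(i\eta)\to-i$. So all subsequential limits have the same law, and the proof of Theorem \ref{th:main} is complete. \qed

\end{document}
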